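\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{prob}[theo]{Problem}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\defeq}{\coloneqq}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Coloring graphs without large cliques with $\Delta/3$ colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vizing asked in 1968 how large the chromatic number of a graph $G$ can be in terms of its maximum degree $\Delta$ and its clique number $\omega$. We prove that
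\[
\chi(G)\leq\left(\frac13+o(1)\right)\Delta
\qquad\text{whenever}\qquad
\omega\leq\frac{\Delta^{3/7}}{\log^5\Delta}.
\]
The constant $1/3$ is best possible once $\omega\geq C\Delta^{1/3}\log^{4/3}\Delta$. This answers Vizing's question asymptotically for $\omega=\Delta^\theta$ with $1/3<\theta<3/7$. In that range the best bound in the literature was $(0.881+o(1))\Delta$, and Reed's conjecture predicts only $(1/2+o(1))\Delta$. As in the triangle-free case, the proof starts from a uniformly random partial coloring. The new ingredients are a switching argument for random independent sets and a recoloring step in which one vertex evicts two of its neighbors.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Vizing's problem}

Graphs are finite and simple, logarithms are natural, and $o(1)$ refers to the limit $\Delta\to\infty$. Let $f(\Delta,\omega)$ be the largest chromatic number of a graph with maximum degree at most $\Delta$ and clique number at most $\omega$. The problem of estimating $f$ goes back to Vizing \cite{Viz}.

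For triangle-free graphs, Johansson \cite{Joh} proved that $f(\Delta,2)=O(\Delta/\log\Delta)$, and Molloy \cite{Mol} sharpened this to $(1+o(1))\Delta/\log\Delta$. Bernshteyn, Brazelton, Cao, and Kang \cite{BBCK} then found an essentially optimal lower bound on the number of colorings above Molloy's threshold. The threshold itself is known to be optimal only up to a factor of $2$. A recent preprint \cite{OAI} proves that $f(\Delta,\omega)=O_\omega(\Delta/\log\Delta)$ for every fixed $\omega$. For large cliques, the guiding statement is Reed's conjecture \cite{Reed} that $f(\Delta,\omega)\leq\lceil(\Delta+1+\omega)/2\rceil$, which Reed proved for large $\Delta$ and $\omega\geq(1-10^{-8})\Delta$. Between these extremes, the literature offers the following bounds.

\begin{theo}\label{theo:old}
If $\Delta$ is large and $2\leq\omega\leq\Delta+1$, then:
\begin{enumerate}[label=\textup{(\alph*)}]
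\item $f(\Delta,\omega)\leq\lceil0.881(\Delta+1)+0.119\,\omega\rceil$ \textup{(Hurley, de Joannis de Verclos, and Kang \cite{HJK})};
\item $f(\Delta,\omega)=O\big(\Delta\sqrt{\log\omega/\log\Delta}\big)$ \textup{(Bonamy, Kelly, Nelson, and Postle \cite{BKNP})}.
\end{enumerate}
\end{theo}

Davies, Kang, Pirot, and Sereni \cite{DKPS} improved the constant in (b) enough to confirm Reed's conjecture for large $\Delta$ and $\omega\leq\Delta^\theta$ with $\theta<1/100$. However, these bounds do not determine the asymptotics of $f(\Delta,\Delta^\theta)$ for any fixed $0<\theta<1$. We determine it for an interval of exponents.

\begin{theo}\label{theo:main}
If $\Delta$ is sufficiently large and $G$ is a graph with maximum degree at most $\Delta$ and clique number at most $\Delta^{3/7}/\log^5\Delta$, then
\[
\chi(G)\leq\frac{\Delta}{3}+O\left(\frac{\Delta}{\sqrt{\log\Delta}}\right).
\]
\end{theo}

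The constant $1/3$ comes from Ramsey theory. In a graph with clique number $\omega$, any $(\omega+1)^2$ vertices include three independent ones. Hence a graph with $\Delta+1$ \emph{vertices} can be colored, one triple at a time, with $\Delta/3+O(\omega^2)$ colors. Theorem~\ref{theo:main} says that, in its range of $\omega$, a bound on the degree serves as well as a bound on the number of vertices. Known Ramsey graphs give the following lower bounds; see \S\ref{sec:sharp}.

\begin{prop}\label{prop:sharp}
There is a constant $C_0$ such that, for large $\Delta$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item if $\omega\geq C_0\Delta^{1/3}\log^{4/3}\Delta$, then $f(\Delta,\omega)>\Delta/3$;
\item if $\omega\geq C_0\sqrt{\Delta\log\Delta}$, then $f(\Delta,\omega)>\Delta/2$.
\end{enumerate}
\end{prop}

Part (a) and Theorem~\ref{theo:main} together solve Vizing's problem asymptotically in a polynomial range of clique numbers.

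\begin{corl}\label{corl:exact}
If $C_0\Delta^{1/3}\log^{4/3}\Delta\leq\omega\leq\Delta^{3/7}/\log^5\Delta$, then
\[
f(\Delta,\omega)=\left(\frac13+o(1)\right)\Delta.
\]
\end{corl}

Thus the leading term does not move while $\omega$ grows by a factor of $\Delta^{2/21-o(1)}$. Theorem~\ref{theo:main} also has two immediate consequences.

\begin{corl}
Let $G$ be an $n$-vertex graph of sufficiently large maximum degree $\Delta$ whose clique number is at most $\Delta^{3/7}/\log^5\Delta$. Then $G$ satisfies Reed's conjecture, and it has an independent set of size at least $(3-o(1))n/\Delta$.
\end{corl}

By Proposition~\ref{prop:sharp}(b), the exponent $3/7$ in Theorem~\ref{theo:main} cannot be raised above $1/2$. We expect $1/2$ to be the correct value, but our argument does not reach it.

\subsection{Overview of the proof}

Our starting point is the method of \cite{Mol,Ber,BBCK}. One samples a proper partial coloring uniformly at random, studies it by resampling neighborhoods, and applies the Local Lemma. When all other color classes are fixed, a given class is a uniformly random independent set $I$ in an induced subgraph. The local analysis of such sets is due to Shearer \cite{She} and was developed in \cite{DJPR,DKPS}.

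With slightly more than $\Delta/3$ colors, an uncolored vertex sees a positive fraction of the colors at most twice. So we would like to prove that a vertex $y$ rarely has two or fewer neighbors in $I$, unless $\P[y\in I]$ is much larger than $1/\Delta$. Resampling the neighborhood of $y$ gives this when $\omega$ is well below $\Delta^{1/3}$. Above that point, which is where Theorem~\ref{theo:main} becomes sharp, the statement is false. For example, join $y$ to a graph on $\omega^{2-o(1)}$ vertices with clique number less than $\omega$ and no independent triple. Then $y$ almost always has exactly two neighbors in $I$, while $\P[y\in I]=\omega^{-3+o(1)}$. Call vertices in such a position \emph{pinned}; a precise definition appears in \S\ref{sec:defs}. We handle them as follows.

\begin{enumerate}
\item Suppose a neighbor $u\in I$ of a pinned vertex $y$ pins many other vertices $v$. We resample the neighborhood of such a $v$. By Tur\'an's theorem, the new pair of vertices of $I$ has a fair chance of avoiding $N(y)$, which leaves $y$ with a single neighbor in $I$. That outcome is rare, so the situation we started from is unlikely. This switching occupies \S\S\ref{sec:defs}--\ref{sec:switch}.

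\item Suppose instead that both neighbors of $y$ in $I$ pin few vertices. Then we allow $y$ to take the color and evict them. A counting argument shows that enough such colors exist to color almost every vertex left blank, and each colored vertex is unlikely to be evicted. This is done in \S\S\ref{sec:partial}--\ref{sec:evict}.

\item Both steps give only first-moment bounds. To obtain concentration, we first split the graph into polylogarithmically many parts with disjoint palettes and treat the parts independently (\S\ref{sec:split}).
\end{enumerate}

Exchanging vertices of an independent set to exploit a bound on the clique number is an idea of Fajtlowicz \cite{Faj}. Our use of Tur\'an's theorem inside non-neighborhoods is in the spirit of Moon and Moser \cite{MM}. Random splitting is a standard device; see, for instance, \cite{AKS}.

\section{Preliminaries}

We use Hoeffding's inequality and the lopsided form of the Local Lemma.

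\begin{lemma}[\cite{Hoe}]\label{lemma:Hoeffding}
If $X$ is a sum of $n$ independent random variables with values in $[0,b]$, then $\P[X\geq\E[X]+t]\leq\exp(-2t^2/(nb^2))$ for all $t>0$.
\end{lemma}

\begin{lemma}[\cite{ES}; see also {\cite[\S5.1]{AS}}]\label{lemma:LLL}
Let $(A_x)_{x\in X}$ be a finite family of events. Suppose that each $x\in X$ lies in a set $Z(x)\subseteq X$ of size at most $d$ such that
\[
\P\Big[A_x\;\Big|\;\bigcap_{z\in S}\overline{A_z}\Big]\leq p
\]
for every $S\subseteq X\setminus Z(x)$ for which the conditioning event has positive probability. If $4pd\leq1$, then with positive probability no $A_x$ occurs.
\end{lemma}

A \emph{non-edge} is a pair of distinct non-adjacent vertices.

\begin{lemma}[Caro--Wei and Tur\'an; see \cite{AS}]\label{lemma:Turan}
Let $H$ be a graph.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $H$ has an independent set of size at least $\sum_{v}1/(\deg(v)+1)$.
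\item If $H$ has clique number at most $\omega$, then every set $X$ of at least $2\omega$ vertices contains at least $|X|^2/(4\omega)$ non-edges.
\end{enumerate}
\end{lemma}

Part (b) follows from (a) and convexity, which show that the complement of $H[X]$ has average degree at least $|X|/\omega-1\geq|X|/(2\omega)$.

\section{Proof of Theorem~\ref{theo:main}}

\subsection{Standing assumptions and notation}

Fix $\Delta$ and $G$ as in Theorem~\ref{theo:main}. We assume throughout that $\Delta$ is large, and all implicit constants are absolute. Set
\[
\eps\defeq\frac1{\sqrt{\log\Delta}},\qquad
m\defeq\lceil\log^3\Delta\rceil,\qquad
D\defeq\left\lceil\frac{(1+\eps)\Delta}{m}\right\rceil,\qquad
q\defeq\left\lceil\Big(\frac13+2\eps\Big)D\right\rceil.
\]
We will split $G$ into $m$ parts of maximum degree at most $D$ and give each part $q$ colors. We also set
\[
K\defeq\log D,\qquad
\omega\defeq\frac{D^{3/7}}{K^3},\qquad
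M\defeq D^{2/7},\qquad
\ell\defeq\frac{D^{4/7}}{K^2}.
\]
The clique number of $G$ is at most $\omega$. We record for later use that
\begin{equation}\label{eq:params}
M^2\omega=\frac{D}{K^3},\qquad
\omega\ell=\frac{D}{K^5},\qquad
\frac{\omega^2}{\ell}=\frac{M}{K^4},\qquad
\ell\geq4K\omega,\qquad
\frac1{\eps K}\leq2\eps.
\end{equation}
The open and closed neighborhoods of a vertex $v$ are $N(v)$ and $N[v]$. The set of vertices within distance $r$ of $v$ is $N^r[v]$.

\subsection{Resampling a neighborhood}\label{sec:defs}

In \S\S\ref{sec:defs}--\ref{sec:switch}, $\Gamma$ is an arbitrary graph with maximum degree at most $D$ and clique number at most $\omega$, and neighborhoods are taken in $\Gamma$. For an independent set $I$ and a vertex $v$, let
\[
d_I(v)\defeq|N(v)\cap I|
\qquad\text{and}\qquad
F_v\defeq\{z\in N(v):N(z)\cap I\subseteq N[v]\}.
\]
A vertex $z\in F_v$ is \emph{light} if it forms a non-edge with at most $K\omega$ vertices of $F_v$, and \emph{heavy} otherwise. Let $F_v^*$ be the set of light vertices of $F_v$. A \emph{light pair} of $F_v$ is a non-edge contained in $F_v^*$. We call $F_v$ \emph{thick} if $|F_v^*|\geq|F_v|/2$ and $F_v$ has at least $D/K$ light pairs.

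There are at most $K\omega|F_v^*|/2$ light pairs. Also, Lemma~\ref{lemma:Turan}(a), applied to the complement of $\Gamma[F_v^*]$, gives $|F_v^*|\leq\omega(K\omega+1)$. So if $F_v$ is thick, then
\begin{equation}\label{eq:thick}
2K^3\ell=\frac{2D}{K^2\omega}\leq|F_v^*|\leq|F_v|\leq4K\omega^2.
\end{equation}

\begin{defn}\label{defn:types}
Let $I$ be an independent set in $\Gamma$.
\begin{itemize}
\item A vertex $v$ is \emph{pinned} if $F_v$ is thick and $N(v)\cap I$ is a light pair of $F_v$.
\item A vertex of $I$ is \emph{busy} if it has at least $D/K$ pinned neighbors.
\item A vertex $v$ is \emph{cheap} if it is pinned and neither of its two neighbors in $I$ is busy.
\item A vertex $v$ is \emph{stuck} if $v\notin I$, $d_I(v)\leq2$, and $v$ is not cheap.
\end{itemize}
\end{defn}

Whether $v$ is stuck depends only on the restrictions of $\Gamma$ and $I$ to $N^4[v]$. The following estimate is the core of the paper.

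\begin{prop}\label{prop:key}
There is an absolute constant $C$ with the following property. If $I$ is a uniformly random independent set in $\Gamma$, then every vertex $y$ satisfies
\[
\P[y\text{ is stuck}]\leq\frac CK\big(1+D\cdot\P[y\in I]\big).
\]
\end{prop}

Until the end of \S\ref{sec:switch}, $I$ is uniformly random, $y$ is fixed, and $\pi\defeq\P[y\in I]$.

For any vertex $v$, the set $J\defeq I\setminus N[v]$ determines $F_v$, which consists of the neighbors of $v$ with no neighbor in $J$. Given $J$, the possible values of $I$ are $J\cup\{v\}$ and the sets $J\cup S$ with $S\subseteq F_v$ independent. We call these the \emph{outcomes} for $(v,J)$. They are all equally likely.

\begin{lemma}\label{lemma:easy}
We have:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\P[d_I(y)=1]\leq M\omega\pi+4/M$;
\item $\P[y\notin I,\ d_I(y)\leq2,\text{ and }y\text{ is not pinned}]=O\big((1+D\pi)/K\big)$.
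\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $J=I\setminus N[y]$ and write $F\defeq F_y$. Exactly one outcome contains $y$.

(a) There are $|F|$ outcomes with $d_I(y)=1$. If $|F|\leq M\omega$, their total conditional probability is at most $M\omega\,\P[y\in I\mid J]$. Otherwise Lemma~\ref{lemma:Turan}(b) gives at least $M|F|/4$ outcomes with $d_I(y)=2$, so this probability is at most $4/M$. Averaging over $J$ proves (a).

(b) The probability that $y\notin I$ and $d_I(y)=0$ equals $\pi$, and (a) handles $d_I(y)=1$. Since $1+M\omega\leq D/K$ and $M\geq K$, both are $O((1+D\pi)/K)$. It remains to treat $d_I(y)=2$.

Let $T$ be the number of independent triples in $F$, and let $Q$ be the set of heavy vertices. For $z\in Q$, let $n_z>K\omega$ be the number of vertices of $F$ that form a non-edge with $z$. These vertices contain at least $n_z^2/(4\omega)\geq Kn_z/4$ non-edges, and each such non-edge forms an independent triple with $z$. Therefore
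\[
\sum_{z\in Q}n_z\leq\frac{12T}{K}.
\]
In particular, at most $12T/K$ non-edges of $F$ fail to be light pairs.

If $F$ is not thick, then either it has fewer than $D/K$ light pairs or $|Q|>|F^*_y|$. In the latter case, the number of light pairs is at most $K\omega|Q|/2\leq6T/K$. So in every case, at most $18T/K+D/K$ outcomes have $d_I(y)=2$ with $y$ not pinned. There are at least $T$ outcomes in total, so the conditional probability of this event is at most $18/K+(D/K)\,\P[y\in I\mid J]$. Now average over $J$.
\end{proof}

\subsection{Vertices pinned by the same pair}

For distinct vertices $a$ and $b$, let
\[
B(a,b)\defeq\{z:N(z)\cap I=\{a,b\}\}.
\]
Put $s\defeq\lceil10K\rceil$. Call $I$ \emph{exceptional} if, for some $a$ and $b$, the set $B(a,b)$ meets $N[y]$ and contains an independent set of size $s$.

\begin{lemma}\label{lemma:bundle}
The probability that $I$ is exceptional is at most $D^{-3}$. If $I$ is not exceptional, $B(a,b)$ meets $N[y]$, and $W$ is the set of pinned vertices in $B(a,b)$, then
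\[
\sum_{v\in W}\frac1{|F_v|}\leq10K
\qquad\text{and}\qquad
|W|\leq\frac{D}{2K}.
\]
\end{lemma}

\begin{proof}
Fix $a$ and $b$. Suppose that $B(a,b)$ contains an independent set $S$ of size $s$, so in particular $a,b\in I$. For each $S'\subseteq S$, the set $I'\defeq(I\setminus\{a,b\})\cup S'$ is independent. Moreover, $I'$ determines $I$, because $I=(I'\setminus N(a))\cup\{a,b\}$. Hence such sets $I$ have total probability at most $2^{-s}\leq D^{-6}$. If $B(a,b)$ meets $N[y]$, then $a$ and $b$ have a common neighbor in $N[y]$. There are at most $(D+1)\binom D2\leq D^3$ such pairs, which proves the first assertion.

Now let $v\in W$. All neighbors of $v$ in $W$ belong to $F_v$, and so do $a$ and $b$. Thus $v$ has fewer than $|F_v|$ neighbors in $W$. By Lemma~\ref{lemma:Turan}(a), $W$ contains an independent set of size at least $\sum_{v\in W}1/|F_v|$, so this sum is at most $s-1\leq10K$. Finally, \eqref{eq:thick} gives $|W|\leq40K^2\omega^2\leq D/(2K)$.
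\end{proof}

The next quantity controls multiplicities in the switching. For a pinned vertex $v$, define
\[
\varphi_v\defeq\frac{|\{z\in N(y)\cap N(v):N(z)\cap I=N(v)\cap I\}|}{|F_v|},
\]
and set $\varphi_v\defeq0$ if $v$ is not pinned. Let $\Phi\defeq\sum_v\varphi_v$. Each $z\in N(y)$ contributes at most $D$ to $\Phi$. By Lemma~\ref{lemma:bundle}, it contributes at most $10K$ unless $I$ is exceptional. It follows that
\begin{equation}\label{eq:Phi}
\E[\Phi]\leq11KD
\qquad\text{and}\qquad
\E\big[\Phi\cdot\ind_{\{d_I(y)=1\}}\big]\leq10KD\cdot\P[d_I(y)=1]+\frac1D.
\end{equation}

\subsection{The switching}\label{sec:switch}

Say that a vertex $v$ \emph{splits} $y$ if $v$ is pinned, $d_I(y)=2$, and exactly one of the two neighbors of $y$ in $I$ is adjacent to $v$.

\begin{lemma}[Switching]\label{lemma:switch}
For every vertex $v$,
\[
\P[v\text{ splits }y]\leq\frac{64M}{K^3}\,\E\big[\varphi_v\cdot\ind_{\{d_I(y)=1\}}\big]+\frac4{K^3}\,\E[\varphi_v].
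\]
\end{lemma}

\begin{proof}
We prove the inequality conditionally on $J=I\setminus N[v]$. We may assume that $F_v$ is thick and that $y$ has exactly one neighbor in $J$, since otherwise $v$ splits $y$ in no outcome. Note that then $y\neq v$ and $y\notin F_v$. Put
\[
X\defeq F_v^*\cap N(y)
\qquad\text{and}\qquad
X'\defeq F_v^*\setminus N(y).
\]
The vertex $v$ is pinned in exactly the outcomes $J\cup P$ where $P$ is a light pair. It splits $y$ exactly when $P$ has one end in $X$ and the other in $X'$. If $n$ is the number of such pairs, then the definition of lightness gives
\begin{equation}\label{eq:n}
n\leq K\omega\cdot\min\{|X|,|X'|\}.
\end{equation}
If $z\in X$ is adjacent to both ends of a light pair $P$, then $z$ is counted in the numerator of $\varphi_v$ in the outcome $J\cup P$, because $z$ has no neighbor in $J$.

\smallskip
\emph{Case 1: $|X'|\geq\ell$.} Each $z\in X$ is light, so it has at least $|X'|-K\omega\geq|X'|/2\geq2\omega$ neighbors in $X'$. By Lemma~\ref{lemma:Turan}(b), these neighbors contain at least $|X'|^2/(16\omega)$ light pairs $P$. In each of the corresponding outcomes, $d_I(y)=1$ and $z$ is counted in $\varphi_v$. Since $F_v$ is thick, $|F_v|\leq4\max\{|X|,|X'|\}$. Therefore
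\[
\sum_{\text{outcomes}}\varphi_v\cdot\ind_{\{d_I(y)=1\}}
\geq\frac{|X|\,|X'|^2}{16\omega|F_v|}
\geq\frac{\ell}{64\omega}\min\{|X|,|X'|\}
\geq\frac{\ell}{64K\omega^2}\,n
=\frac{K^3}{64M}\,n,
\]
where the last two steps use \eqref{eq:n} and \eqref{eq:params}.

\smallskip
\emph{Case 2: $|X'|<\ell$.} By \eqref{eq:n} and \eqref{eq:params}, $n\leq K\omega\ell=D/K^4$. Let $P$ be any light pair. By \eqref{eq:thick}, the number of vertices of $X$ adjacent to both ends of $P$ is at least
\[
|F_v^*|-\ell-2(K\omega+1)\geq\frac{|F_v^*|}{2}\geq\frac{|F_v|}{4}.
\]
So $\varphi_v\geq1/4$ in the outcome $J\cup P$. There are at least $D/K$ light pairs, and hence
\[
\sum_{\text{outcomes}}\varphi_v\geq\frac{D}{4K}\geq\frac{K^3}{4}\,n.
\]

In both cases, dividing by the number of outcomes gives the conditional inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
By Lemma~\ref{lemma:easy}(b), it suffices to bound the probability that $y$ is pinned but not cheap. Let $\Sigma$ be the number of vertices that split $y$. We sum Lemma~\ref{lemma:switch} over $v$ and apply \eqref{eq:Phi} and Lemma~\ref{lemma:easy}(a):
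\[
\E[\Sigma]\leq\frac{64M}{K^3}\left(10KD\Big(M\omega\pi+\frac4M\Big)+\frac1D\right)+\frac{44D}{K^2}
=O\left(\frac{D}{K^2}(1+D\pi)\right).
\]
The last step uses $M^2\omega\leq D$. This is the inequality that limits the exponent to $3/7$.

Suppose that $y$ is pinned but not cheap and that $I$ is not exceptional. Write $N(y)\cap I=\{a,b\}$, where $a$ is busy. Of the at least $D/K$ pinned neighbors of $a$, at most $D/(2K)$ lie in $B(a,b)$, by Lemma~\ref{lemma:bundle}. Each of the others splits $y$, so $\Sigma\geq D/(2K)$. By Markov's inequality,
\[
\P[y\text{ is pinned but not cheap}]\leq D^{-3}+\frac{2K}{D}\,\E[\Sigma]=O\left(\frac{1+D\pi}{K}\right).\qedhere
\]
\end{proof}

\subsection{Splitting the graph}\label{sec:split}

From now on, neighborhoods and distances are taken in $G$, and $V\defeq V(G)$.

Assign each vertex to one of $m$ parts, independently and uniformly at random. By Lemma~\ref{lemma:Hoeffding}, a given vertex has more than $D$ neighbors in some part with probability at most $m\exp(-2\eps^2\Delta/m^2)$. This event is mutually independent of the corresponding events for vertices at distance more than $2$. So Lemma~\ref{lemma:LLL} yields a partition
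\[
V=V_1\cup\dots\cup V_m
\]
in which every vertex of $G$ has at most $D$ neighbors in each part. We fix this partition. It lets us turn first-moment estimates into degree bounds.

\begin{lemma}\label{lemma:spread}
Let $\xi$ be a random function from $V$ to a finite set whose restrictions to $V_1,\dots,V_m$ are independent. Let $U\subseteq V$ be a random set, and let $\eta>0$. Assume that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item for $y\in V_i$, the event $y\in U$ is determined by the values of $\xi$ on $V_i\cap N^4[y]$;
\item for all $x\in V$ and $y\in N(x)$, conditionally on any values of $\xi$ outside $N^6[x]$, the probability that $y\in U$ is at most $\eta$.
\end{enumerate}
Then, with positive probability, every vertex has at most $(\eta+\eps)mD$ neighbors in $U$.
\end{lemma}

\begin{proof}
Let $A_x$ be the event that $x$ has more than $(\eta+\eps)mD$ neighbors in $U$. Condition on the values of $\xi$ outside $N^6[x]$. The restrictions of $\xi$ to the parts remain independent. So the $m$ variables $|N(x)\cap V_i\cap U|$ are independent, take values in $[0,D]$, and have expectations at most $\eta D$. By Lemma~\ref{lemma:Hoeffding}, the conditional probability of $A_x$ is at most
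\[
\exp(-2\eps^2m)\leq\exp(-2\log^2\Delta).
\]
If $z\notin N^{11}[x]$, then $A_z$ is determined by the values of $\xi$ on $N^5[z]$, which is disjoint from $N^6[x]$. Hence Lemma~\ref{lemma:LLL} applies with $Z(x)=N^{11}[x]$ and $d=\Delta^{12}$.
\end{proof}

\subsection{A partial coloring with few flaws}\label{sec:partial}

Fix disjoint palettes $L_1,\dots,L_m$, each of size $q$. A \emph{partial coloring} is a map $\sigma$ that assigns to each $v\in V_i$ either a color in $L_i$ or the value \emph{blank}, so that adjacent vertices never receive the same color. For $c\in L_i$, let
\[
I_c\defeq\sigma^{-1}(c)
\qquad\text{and}\qquad
\Gamma_c\defeq G\big[\{v\in V_i:\sigma(v)\text{ is }c\text{ or blank}\}\big].
\]
The graph $\Gamma_c$ has maximum degree at most $D$ and clique number at most $\omega$, and $I_c$ is an independent set in it.

Let $y\in V_i$ be blank and let $c\in L_i$. We say that $c$ is \emph{cheap for $y$}, or \emph{stuck for $y$}, if $y$ has that property with respect to $\Gamma_c$ and $I_c$. If $c$ is neither, then it appears on at least three neighbors of $y$. A blank vertex is \emph{flawed} if at least $\eps D$ colors are stuck for it.

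\begin{lemma}\label{lemma:flaws}
There is a partial coloring in which every vertex has at most $(4C+1)\eps mD$ flawed neighbors, where $C$ is the constant from Proposition~\ref{prop:key}.
\end{lemma}

\begin{proof}
Choose a partial coloring $\sigma$ uniformly at random. As the palettes are disjoint, its restrictions to the parts are independent. We apply Lemma~\ref{lemma:spread} to $\xi=\sigma$ and the set $U$ of flawed vertices. Condition (i) holds by the remark after Definition~\ref{defn:types}.

To check (ii), fix $x\in V$ and $y\in N(x)\cap V_i$. Let $\P'$ denote probability conditional on given values of $\sigma$ outside $N^6[x]$. Fix $c\in L_i$, and condition further on all the color classes other than $I_c$. This determines $\Gamma_c$. The set $I_c\cap N^6[x]$ is now a uniformly random independent set in the subgraph $\Gamma$ of $\Gamma_c$ induced by those vertices in $N^6[x]$ that have no neighbor in $I_c\setminus N^6[x]$.

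The graphs $\Gamma$ and $\Gamma_c$ agree on $N^5[x]$, which contains $N^4[y]$. So if $y$ belongs to $\Gamma_c$, then $c$ is stuck for $y$ exactly when $y$ is stuck with respect to $\Gamma$ and $I_c\cap N^6[x]$. If $y$ does not belong to $\Gamma_c$, then $y$ is not blank. We apply Proposition~\ref{prop:key} and average over the other color classes to get
\[
\P'[y\text{ is blank and }c\text{ is stuck for }y]\leq\frac CK\big(1+D\cdot\P'[\sigma(y)=c]\big).
\]
Since $q\leq D$ and the events $\sigma(y)=c$ are disjoint, the sum of the right-hand side over $c\in L_i$ is at most $2CD/K$. By Markov's inequality and \eqref{eq:params},
\[
\P'[y\text{ is flawed}]\leq\frac{2C}{\eps K}\leq4C\eps.
\]
Thus (ii) holds with $\eta=4C\eps$.
\end{proof}

\subsection{Evictions}\label{sec:evict}

Fix a partial coloring $\sigma$ given by Lemma~\ref{lemma:flaws}. Let $Y$ be the set of blank vertices that are not flawed. For $y\in Y$, let $\Lambda(y)$ be the set of colors that are cheap for $y$.

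\begin{lemma}\label{lemma:lists}
Every $y\in Y\cap V_i$ satisfies $|\Lambda(y)|\geq|N(y)\cap Y\cap V_i|+3\eps D$.
\end{lemma}

\begin{proof}
Let $a\defeq|\Lambda(y)|$, and let $b<\eps D$ be the number of colors that are stuck for $y$. Each cheap color appears twice on $N(y)$. Each of the $q-a-b$ colors of $L_i$ that are neither cheap nor stuck appears at least three times. So the number of colored neighbors of $y$ in $V_i$ is at least
\[
2a+3(q-a-b)=3q-a-3b\geq D+3\eps D-a.
\]
Since $y$ has at most $D$ neighbors in $V_i$, at most $a-3\eps D$ of them are blank.
\end{proof}

Vertices in different parts have disjoint lists. By Lemma~\ref{lemma:lists}, a greedy algorithm therefore finds a proper coloring $\tau$ of $G[Y]$ with $\tau(y)\in\Lambda(y)$ for all $y\in Y$. We call such a map a \emph{$\Lambda$-coloring}. It \emph{evicts} a vertex $u$ colored by $\sigma$ if $\tau(y)=\sigma(u)$ for some $y\in N(u)\cap Y$.

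\begin{lemma}\label{lemma:evict}
There is a $\Lambda$-coloring for which every vertex has at most $2\eps mD$ evicted neighbors.
\end{lemma}

\begin{proof}
Choose a $\Lambda$-coloring $\tau$ uniformly at random, and extend it to $V$ by a constant dummy value. Its restrictions to the parts are independent. Whether $u\in V_i$ is evicted depends only on the values of $\tau$ on $N(u)\cap V_i$. So condition (i) of Lemma~\ref{lemma:spread} holds for the set $U$ of evicted vertices.

Let $u\in N(x)$ have color $c$ under $\sigma$. Suppose that $c\in\Lambda(y)$ for some $y\in N(u)\cap Y$. Every such $y$ is cheap with respect to $\Gamma_c$ and $I_c$. This means that $y$ is a pinned neighbor of $u$ and that $u$ is not busy. Hence there are fewer than $D/K$ such vertices $y$, and they all lie in $N^2[x]$.

By Lemma~\ref{lemma:lists}, given the values of $\tau$ at all other vertices, $\tau(y)$ is uniform on a set of at least $3\eps D$ colors. So, conditionally on any values of $\tau$ outside $N^6[x]$, the probability that $u$ is evicted is at most
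\[
\frac DK\cdot\frac1{3\eps D}\leq\eps.
\]
Thus Lemma~\ref{lemma:spread} applies with $\eta=\eps$.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{theo:main}}

Take $\tau$ from Lemma~\ref{lemma:evict}. Color $Y$ according to $\tau$, and let every colored vertex that is not evicted keep its color under $\sigma$. The result is a proper partial coloring with $mq$ colors.

The uncolored vertices are the flawed ones and the evicted ones. By Lemmas~\ref{lemma:flaws} and~\ref{lemma:evict}, they induce a graph of maximum degree at most $(4C+3)\eps mD$. We color this graph greedily with new colors. Since $mD=(1+O(\eps))\Delta$ and $m\leq\eps\Delta$, we conclude that
\[
\chi(G)\leq mq+(4C+3)\eps mD+1=\left(\frac13+O(\eps)\right)\Delta.
\]
This proves Theorem~\ref{theo:main}.\qed

\section{Sharpness examples}\label{sec:sharp}

Let $R(s,t)$ denote the Ramsey number. Mattheus and Verstraete \cite{MV} and Kim \cite{Kim}, respectively, proved that there is a constant $c>0$ such that, for large $t$,
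\[
R(4,t)\geq\frac{ct^3}{\log^4t}
\qquad\text{and}\qquad
R(3,t)\geq\frac{ct^2}{\log t}.
\]

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Suppose that $R(k+1,\lfloor\omega\rfloor+1)>\Delta+1$. Then some graph on $\Delta+1$ vertices has independence number at most $k$ and clique number at most $\omega$. Its maximum degree is at most $\Delta$, and its chromatic number is at least $(\Delta+1)/k$. If $C_0$ is large enough, the two bounds above verify the supposition with $k=3$ in case (a) and with $k=2$ in case (b).
\end{proof}

\section{Open problems}

By the Erd\H{o}s--Szekeres bound $R(k,\omega+1)=O_k(\omega^{k-1})$, a graph on $\Delta+1$ vertices with clique number $\omega$ can be colored with $\Delta/k+O_k(\omega^{k-1})$ colors. Theorem~\ref{theo:main} suggests that such small graphs are asymptotically the hardest to color.

\begin{conj}\label{conj:stairs}
For every fixed integer $k\geq3$ and every fixed $0<\theta<1/(k-1)$,
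\[
f(\Delta,\Delta^\theta)\leq\left(\frac1k+o(1)\right)\Delta.
\]
\end{conj}

By the argument of \S\ref{sec:sharp}, this bound would be sharp for $1/k<\theta<1/(k-1)$ whenever $R(k+1,t)=t^{k-o(1)}$. The limit of $f(\Delta,\Delta^\theta)/\Delta$ would then be a step function of $\theta$. We have proved the case $k=3$ for $\theta<3/7$, and the range $3/7\leq\theta<1/2$ remains open. One way forward would be to improve Lemma~\ref{lemma:easy}(a) for the outcomes that arise in Case~1 of the switching.

The results of \cite{BBCK} hold for list coloring and DP-coloring. Our splitting of the palette in \S\ref{sec:partial} has no direct analogue in those settings.

\begin{prob}
Does Theorem~\ref{theo:main} hold for the list chromatic number, or for the DP-chromatic number?
\end{prob}

Finally, our argument says nothing about the leading constant of $f(\Delta,2)$. The conjecture of \cite{BBCK}, which would make that constant $1/2$, remains open.

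\end{document}
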